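\documentclass[a4paper]{article}

\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage[margin=2.54cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sym}{sym}

\title{The prescribed Ricci curvature problem on closed manifolds up to a conformal factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $M$ be a closed manifold of dimension at least~3 and $T$ a symmetric (0,2)-tensor field on~$M$. We look for a smooth Riemannian metric $g$ and a smooth function $f>0$ such that the Ricci curvature of $g$ equals~$fT$. When $T$ is positive-definite, we prove that they exist if and only if $M$ carries some metric of positive Ricci curvature. When $T$ is negative-definite, they always exist. In both cases, $f$ can be taken arbitrarily close in measure to any sufficiently small positive constant. No symmetry, curvature or smallness assumptions are imposed on~$T$.
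\end{abstract}

\tableofcontents

\section{Introduction}\label{sec_intro}

Let $T$ be a symmetric (0,2)-tensor field on a smooth manifold~$M$. In its classical form, the prescribed Ricci curvature problem asks for a Riemannian metric $g$ with
\begin{align}\label{eq_basic}
\Ric g=T.
\end{align}
D.~DeTurck proved in~\cite{D81} that this equation is solvable near every point where $T$ is nondegenerate. Global solutions are much harder to come by. Accounts of the subject are given in~\cite[Chapter~5]{Besse} and~\cite{BP}.

From now on, let $M$ be closed. Large multiples of a positive-definite tensor field are never Ricci tensors; see~\cite{DK,H84}. R.~Hamilton~\cite{H84} and D.~DeTurck~\cite{D85} therefore proposed to regard the scale of $T$ as an unknown and to study the equation
\begin{align}\label{eq_const}
\Ric g=cT
\end{align}
for a metric $g$ and a constant $c>0$. In dimensions~3 and higher, the published existence results for~\eqref{eq_const} that we are aware of need special structure. Either $T$ is close to the Ricci curvature of a distinguished metric, as in~\cite{H84,D85,Dn,Dy}, or the data are K\"ahler, or they have a large symmetry group.

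The symmetric case is best understood on homogeneous spaces. A.~Pulemotov~\cite{P16} solved~\eqref{eq_const} for all invariant $T>0$ when the isotropy group is maximal. M.~Gould and A.~Pulemotov~\cite{GP} allowed intermediate subgroups and found inequalities for $T$ that guarantee a solution. Further progress was made in~\cite{LW,PZ1,PZ2}. These papers show that restrictions on the shape of $T$ cannot be dropped if one insists on invariant metrics. They leave open whether the shape of a Ricci tensor is restricted at all once symmetry is abandoned.

We answer this question for definite tensors, understanding shape as conformal class. In other words, we free the scale of $T$ at every point and consider
\begin{align}\label{eq_conf}
\Ric g=fT
\end{align}
for a metric $g$ and a function $f>0$. If $T$ is positive-definite, a solution can only exist when $M$ admits positive Ricci curvature. Our main result, Theorem~\ref{thm_main}, shows that there is no other obstruction in any dimension $n\ge3$. If $T$ is negative-definite, there is no obstruction whatsoever. Thus, the negative Ricci curvature produced on every such $M$ by J.~Lohkamp~\cite{L94}, and by L.~Gao and S.-T.~Yau~\cite{GY} for $n=3$, can be placed in any conformal class. To the best of our knowledge, these are the first existence results of this kind that hold for all definite tensor fields on closed manifolds of dimension~3 or higher.

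Theorem~\ref{thm_main} also bears on~\eqref{eq_const}. For every sufficiently small $c>0$, it produces solutions of~\eqref{eq_conf} in which $f$ is nearly equal to $c$ outside a set of arbitrarily small volume. On that set, $f$ may be large. We do not decide whether $f$ can always be made constant, or even uniformly close to a constant.

Our proof is not variational. Following~\cite{D81}, we introduce a diffeomorphism $\varphi$ as an additional unknown and solve $\Ric g=f\varphi^*T$. We begin with any metric whose Ricci curvature has the right sign, decompose the error into finitely many elementary terms, and remove them one at a time by rapid oscillations of $g$, $\varphi$ and~$f$. This strategy comes from J.~Nash's paper~\cite{N54} and M.~Gromov's convex integration~\cite{Gr}; see~\cite{MS,DS} for its use with elliptic systems and conservation laws, and~\cite{L95} for earlier flexibility theorems about Ricci curvature. The main difficulty is that the Bianchi identity severely limits the available oscillations. We overcome it by concentrating curvature in thin layers, and then in thinner layers inside those. The process stops after finitely many steps. A fixed-point argument, in the spirit of M.~G\"unther's work~\cite{Gu} on isometric embeddings, then gives an exact solution, and elliptic regularity shows that it is smooth.

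The paper has the following structure. Section~\ref{sec_main} contains the statement of Theorem~\ref{thm_main}, its proof and two corollaries. In Section~\ref{sec_hom}, we compare the theorem with the known results on homogeneous spaces. Section~\ref{sec_iter} records a consequence for Ricci iterations.

\section{The existence of metrics with prescribed Ricci curvature}\label{sec_main}

Throughout this section, $M$ is a closed connected manifold of dimension $n\ge3$. All objects are smooth unless we say otherwise. Fix a Riemannian metric $T$ on $M$ and a sign $\varsigma\in\{1,-1\}$, and write
\begin{align*}
R(g)=\varsigma\Ric g.
\end{align*}
The tensor field to be prescribed is~$\varsigma T$. Volumes are measured with respect to~$T$.

\subsection{Preliminaries}

The constructions below depend on a metric $g$, which will be clear from the context. We use it to identify vectors with covectors, and symmetric bilinear forms with self-adjoint operators. Forms carry the Hilbert--Schmidt norm. We set $\xi\odot v=\frac12(\xi\otimes v+v\otimes\xi)$ and $\xi^2=\xi\odot\xi$. The symbol $b\otimes\xi$ stands for the linear map $X\mapsto\langle\xi,X\rangle b$.

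Given a symmetric form $K$ and a unit vector $\xi$, define
\begin{align*}
P(K)=\tfrac12(\tr K)g-K,\qquad W_\xi(K)=K+2\xi\odot P(K)\xi.
\end{align*}
The form $W_\xi(K)$ agrees with $K$ on $\xi^\perp$ and has $\xi$ as an eigenvector with eigenvalue $\tr K|_{\xi^\perp}$. In particular, it is positive-definite if $K$ is. We call $K$ a \emph{$\xi$-layer} if $P(K)\xi=0$ or, equivalently, $K=W_\xi(K)$. Suppose $\eta$ is a unit vector orthogonal to $\xi$, and let $\pi_V$ be the orthogonal projection onto $V=\{\xi,\eta\}^\perp$. Direct computation shows that
\begin{align}\label{eq_alg}
P(\xi\odot v)\xi=-\tfrac12v,\qquad P(W_\eta(K))\xi=(\tr K|_V)\xi-\pi_VK\xi.
\end{align}
We denote by $\mathcal C$ the open convex cone of forms $K$ with $K>0$ and $P(K)>0$.

For a positive-definite form $\Gamma$, put
\begin{align*}
Q_\xi(\Gamma)=2\xi\odot P(\Gamma)\xi+\big\langle\Gamma^{-1}P(\Gamma)\xi,P(\Gamma)\xi\big\rangle\xi^2.
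\end{align*}
Let $Q(\Gamma)$ be the average of $Q_\xi(\Gamma)$ over all unit vectors~$\xi$. It is homogeneous of degree~1 in~$\Gamma$. Let $\kappa(\Gamma)$ be the ratio of the largest eigenvalue of $\Gamma$ to the smallest.

\begin{definition}
A \emph{tolerance} is a continuous function $\tau:[1,\infty)\to(0,1)$. We abbreviate $\tau(\kappa(\Gamma))$ to~$\tau(\Gamma)$. The set $\mathcal A_\tau$ consists of the pairs of symmetric forms $(\Gamma,E)$ such that $\Gamma>0$ and
\begin{align}\label{eq_A}
|E-\mu Q(\Gamma)|<\mu\,\tau(\Gamma)|\Gamma|\qquad\mbox{for some}~\mu\in(0,\tau(\Gamma)).
\end{align}
\end{definition}

The set $\mathcal A_\tau$ is open and invariant under positive scaling. For fixed $\Gamma$, it is convex in~$E$. Membership in it is also an open condition on the metric~$g$. When $\Gamma$ and $E$ are tensor fields, the inclusion $(\Gamma,E)\in\mathcal A_\tau$ is meant at every point.

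\subsection{The main theorem}

\begin{theorem}\label{thm_main}
Suppose $g_0$ is a Riemannian metric on $M$ such that $\varsigma\Ric g_0$ is positive-definite. There exists $c_0>0$ with the following property. For all $c\in(0,c_0)$ and $\epsilon\in(0,1)$, one can find a Riemannian metric $g$ and a function $f$ such that
\begin{align*}
\Ric g=\varsigma fT,\qquad f>(1-\epsilon)c,\qquad \vol\{|f-c|\ge\epsilon c\}<\epsilon.
\end{align*}
Moreover, there is a diffeomorphism $\Phi$ of $M$, $\epsilon$-close to the identity in $C^0$, such that $\Phi^*g$ is $\epsilon$-close to $g_0$ in~$C^1$.
\end{theorem}

The proof occupies Subsections~\ref{sub_lemmas}--\ref{sub_final}. We work with \emph{triples} $(g,\varphi,f)$ consisting of a metric, a diffeomorphism of $M$ and a positive function. To each triple we attach the metric
\begin{align*}
\Gamma=f\varphi^*T,
\end{align*}
and our aim is to achieve $R(g)=\Gamma$. Subsection~\ref{sub_initial} produces a triple with $R(g)-\Gamma\in\mathcal C$. Subsection~\ref{sub_key} turns it into one with $(\Gamma,R(g)-\Gamma)\in\mathcal A_\tau$, for any prescribed tolerance~$\tau$. Subsection~\ref{sub_exact} removes the remaining error.

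\subsection{Some preparatory lemmas}\label{sub_lemmas}

We will use two elementary facts. First, an interior point of the convex cone generated by a set is a combination, with positive coefficients, of finitely many elements of the set that span the ambient space. Second, every open cover of $M$, or of a compact subset of $M$, has a finite open refinement made up of $n+1$ families of pairwise disjoint sets.

Suppose $\ell$ and $\ell'$ are functions with pointwise independent differentials. Their gradients span a plane. We regard the $g$-orthogonal projection onto this plane as a symmetric form.

\begin{lemma}\label{lem_decomp}
Let $K_0$ be a tensor field with values in~$\mathcal C$. There are open sets $U_1,\ldots,U_m$ and functions $\ell_j,\ell_j'$ on $U_j$ with independent differentials such that every $K$ sufficiently $C^0$-close to $K_0$ can be written as
\begin{align*}
K=\sum_{j=1}^mw_j\Pi_j(g).
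\end{align*}
Here, $\Pi_j(g)$ is the projection determined by $\ell_j$ and $\ell_j'$, and $w_j\ge0$ has compact support in~$U_j$.
\end{lemma}

\begin{proof}
A form of trace~2 lies in the closure of $\mathcal C$ if and only if its eigenvalues lie in $[0,1]$. The extreme points of this set of forms are the orthogonal projections of rank~2. Hence $\mathcal C$ is the interior of the convex cone they generate. At a given point, write $K_0$ as a positive combination of a spanning set of such projections, and extend the corresponding planes using linear functions in a chart. In a neighbourhood of the point, every $K$ close to $K_0$ is a combination of the extended projections with smooth positive coefficients. A partition of unity completes the proof.
\end{proof}

\begin{lemma}\label{lem_span}
There are a finite set $\Xi$ of unit vectors in $\mathbb R^n$ and numbers $\omega_\xi>0$ such that, for every positive-definite form $\Gamma$ on $\mathbb R^n$,
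\begin{align*}
Q(\Gamma)=\sum_{\xi\in\Xi}\omega_\xi Q_\xi(\Gamma),
\end{align*}
and the forms $\Gamma$ and $Q_\xi(\Gamma)$, $\xi\in\Xi$, span the space of symmetric forms.
\end{lemma}

\begin{proof}
Averaging over the sphere is a linear functional on homogeneous quartic polynomials that is positive on the nonzero non-negative ones. It therefore lies in the interior of the cone generated by the evaluations at unit vectors. This gives $\Xi$ and $\omega_\xi$ such that $\sum\omega_\xi q(\xi)$ is the average of every quartic $q$ and no nonzero quartic vanishes on~$\Xi$. The entries of $Q_\xi(\Gamma)$ are restrictions of quartics to the sphere, so the first assertion holds.

Let $\Lambda$ be orthogonal to $\Gamma$ and to $Q_\xi(\Gamma)$ for all $\xi\in\Xi$. With $P=P(\Gamma)$, we have
\begin{align*}
2|\xi|^2\Lambda(\xi,P\xi)+\langle P\Gamma^{-1}P\xi,\xi\rangle\Lambda(\xi,\xi)=0,\qquad \xi\in\mathbb R^n.
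\end{align*}
The polynomial $|\xi|^2$ is irreducible, so it divides one of the factors in the second term. If $\Lambda$ is a multiple of the identity, then $\Lambda\perp\Gamma$ forces $\Lambda=0$. Otherwise, $P\Gamma^{-1}P$ is $\mu$ times the identity, and $\Lambda P+P\Lambda+\mu\Lambda=0$. Diagonalise $\Gamma$, and let $\gamma_i$ and $p_i$ be the eigenvalues of $\Gamma$ and~$P$. Then $\mu=p_i^2/\gamma_i$ for all $i$, and
\begin{align*}
(p_i+p_j+\mu)\Lambda_{ij}=0.
\end{align*}
For $i\ne j$, the sum $p_i+p_j=\tr\Gamma-\gamma_i-\gamma_j$ is positive because $n\ge3$. It follows that $\mu>0$ and that no $p_i$ vanishes. Finally, $2p_i+\mu=p_i(1+\tr\Gamma/(2\gamma_i))\ne0$. Thus, $\Lambda=0$.
\end{proof}

A \emph{phase} is a function $\ell$ on an open set $U\subset M$ with nowhere vanishing differential. Its \emph{direction} is $\xi=d\ell/|d\ell|$. The next lemma describes the oscillations at our disposal.

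\begin{lemma}\label{lem_osc}
Consider a metric $g$, a diffeomorphism $\varphi$ and a phase $\ell$ on~$U$. Let the $\xi$-layers $L(x,s)$ and the vectors $b(x,s)\in T_{\varphi(x)}M$ depend smoothly on $(x,s)\in U\times\mathbb R/\mathbb Z$, have mean zero in $s$, and vanish for $x$ outside a compact subset of~$U$. Assume $d\varphi+b\otimes\xi$ is always invertible. Then, for large $N$, there are metrics $g_N$ and diffeomorphisms $\varphi_N$, equal to $g$ and $\varphi$ outside that subset, such that $g_N\to g$ in $C^1$, $\varphi_N\to\varphi$ in $C^0$, and
\begin{align*}
R(g_N)&=R(g)+L(x,N\ell(x))+o(1),\\
d\varphi_N&=d\varphi+b(x,N\ell(x))\otimes\xi+o(1)
\end{align*}
uniformly as $N\to\infty$. The second formula is understood in local coordinates.
\end{lemma}

\begin{proof}
Let $H$ be the restriction of $L$ to $\xi^\perp$, extended by zero, so that $L=H+(\tr H)\xi^2$. Let $h$ and $z$ be the periodic solutions with mean zero of
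\begin{align*}
\partial_s^2h=-2\varsigma|d\ell|^{-2}H,\qquad \partial_sz=|d\ell|^{-1}b.
\end{align*}
Define $g_N=g+N^{-2}h(x,N\ell)$ and $\varphi_N=\exp_\varphi(N^{-1}z(x,N\ell))$. Only the second derivatives of $g_N-g$ fail to tend to zero. The principal part of the linearised Ricci curvature is
\begin{align}\label{eq_linRic}
h\mapsto-\tfrac12\tr\nabla^2h+\sym\nabla\big(\operatorname{div}h-\tfrac12d\tr h\big).
\end{align}
Since $h\xi=0$, this yields the first formula. The second is immediate. For large $N$, the map $\varphi_N$ is a local diffeomorphism of a closed manifold, hence a covering. It is homotopic to $\varphi$, so the covering has one sheet.
\end{proof}

\subsection{The initial approximation}\label{sub_initial}

If $R(g_0)$ takes values in $\mathcal C$, the following lemma holds with $\varphi$ equal to the identity. In general, the largest eigenvalue of $R(g_0)$ may exceed the sum of the others, and we have to absorb the excess in~$c\varphi^*T$.

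\begin{lemma}\label{lem_initial}
There exists $c_0>0$ such that, for every $c\in(0,c_0)$, one can find diffeomorphisms $\varphi$ arbitrarily $C^0$-close to the identity with $R(g_0)-c\varphi^*T\in\mathcal C$ everywhere.
\end{lemma}

\begin{proof}
Let $\lambda_1\ge\cdots\ge\lambda_n>0$ be the eigenvalues of~$R(g_0)$. The compact set on which $R(g_0)\notin\mathcal C$ is given by $\lambda_1\ge\lambda_2+\cdots+\lambda_n$. It lies in the open set $U=\{\lambda_1>\lambda_2\}$, where the top unit eigenvector $e$ is smooth up to sign. Choose a cutoff $\chi$ with values in $[0,1]$, equal to~1 on this compact set and supported in~$U$. Put $\mu=\chi\sqrt{\lambda_1-\lambda_2}$. Then $R(g_0)-\mu^2e^2$ lies in $\mathcal C$ at every point. It therefore suffices to arrange, for a given $\vartheta\in(0,1)$, that
\begin{align}\label{eq_goal}
|c\varphi^*T-\mu^2e^2|=O(\vartheta).
\end{align}
The constants implied by $O$ in this proof depend only on $n$ and~$\max\mu$.

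Cover $\supp\mu$ by finitely many coordinate patches $U_j\subset U$, at most $n+1$ of them meeting at any point, such that the direction $\xi_j$ of the first coordinate $\ell_j$ on $U_j$ is $\vartheta$-close to~$\pm e$. Choose cutoffs $\chi_j$ with values in $[0,1]$, supported in $U_j$, with $\max_j\chi_j=1$ on~$\supp\mu$. Write $A=\sqrt c\,d\varphi$ and measure its values with~$T$. We start from the identity and choose $c_0$ so small that initially $|A|<\vartheta$. We then modify $\varphi$ on each $U_j$ in turn.

Let $X_1,X_2$ be independent vector fields on $U_j$ annihilated by $d\ell_j$. Set $u=A\xi_j$ and, for $\lambda\ge0$,
\begin{align*}
v_\lambda(s)=u+\lambda A\big(\cos(2\pi s)X_1+\sin(2\pi s)X_2\big),\qquad r(\lambda)=\int_0^1|v_\lambda(s)|\,ds.
\end{align*}
The vector $v_\lambda(s)$ never vanishes. The function $r$ is convex, has its minimum $|u|$ at $\lambda=0$, and tends to infinity. Consequently, the values of $\lambda$ satisfying
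\begin{align*}
\big|r(\lambda)-\max\{|u|,\chi_j\mu\}\big|<\vartheta
\end{align*}
form a nonempty interval at each point, and this interval contains~0 off $\supp\chi_j$. A partition of unity gives a smooth choice of $\lambda$ with compact support in~$U_j$. Parametrise the loop $u'=rv_\lambda/|v_\lambda|$ by $s'=r^{-1}\int_0^s|v_\lambda|$. Then $u'$ has constant norm $r$ and mean~$u$. The map $A+(u'-u)\otimes\xi_j$ is invertible because $u'$ is a positive multiple of a vector in $u+A(\xi_j^\perp)$. Apply Lemma~\ref{lem_osc} with $L=0$ and $b=(u'-u)/\sqrt c$.

For large $N$, this changes the restriction of $A$ to $e^\perp$ by $O(\vartheta)$ and replaces $|Ae|$ with $\max\{|Ae|,\chi_j\mu\}+O(\vartheta)$. Every point is affected at most $n+1$ times. In the end, $A|_{e^\perp}=O(\vartheta)$ and $|Ae|=\mu+O(\vartheta)$ on $U$, while $|A|<\vartheta$ off~$U$. This proves~\eqref{eq_goal}.
\end{proof}

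\subsection{The key construction}\label{sub_key}

Our next objective is to remove a term $w_j\Pi_j(g)$ from the error. Consider a form $\Gamma>0$, orthonormal vectors $\xi,\eta$ and a number $a\ge0$. Put $p=\tr\Gamma|_V$, which is positive since $n\ge3$, and define
\begin{align*}
B_a=W_\xi(\Gamma)+2ap\,\xi^2,\qquad Y_a=B_a+aW_\eta(B_a).
\end{align*}
Formulas~\eqref{eq_alg} give $P(B_a)\xi=-ap\,\xi$ and $P(W_\eta(B_a))\xi=p\,\xi$. Hence $Y_a$ is a $\xi$-layer. Because $W_\eta(\xi^2)=\xi^2+\eta^2$,
\begin{align}\label{eq_Y}
Y_0=W_\xi(\Gamma),\qquad \lim_{a\to\infty}\frac{Y_a}{2pa^2}=\xi^2+\eta^2.
\end{align}
The following lemma trades a term proportional to $Y_a$ for a term proportional to~$W_\eta(\Gamma)$. When $a=0$, no new term appears, and $\eta$ is not needed.

\begin{lemma}\label{lem_key}
For every tolerance $\tau'$, there is a tolerance $\tau$ with the following property. Consider a triple $(g,\varphi,f)$, a phase $\ell$ on $U$ with direction $\xi$, a unit vector field $\eta\perp\xi$ on $U$, a constant $a\ge0$, a function $w\ge0$ with compact support in $U$, and a tensor field~$K$. Assume
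\begin{align*}
R(g)=K+wY_a+\Gamma+E,\qquad (\Gamma,E)\in\mathcal A_\tau.
\end{align*}
Given $\epsilon>0$, there are, for all large $N$, triples $(g_N,\varphi_N,f_N)$ and functions $\alpha_N:M\to[0,a]$ such that
\begin{align*}
R(g_N)=K+\alpha_NW_\eta(\Gamma_N)+\Gamma_N+E_N,\qquad \Gamma_N=f_N\varphi_N^*T,
\end{align*}
and the following statements hold:
\begin{enumerate}
\item $g_N\to g$ in $C^1$, $\varphi_N\to\varphi$ in $C^0$, and $f_N\ge f$.
\item The values of $(\Gamma_N,E_N)$ lie in a compact subset of $\mathcal A_{\tau'}$ independent of~$N$.
\item The functions $\alpha_N$ and $f_N-f$ are supported in a compact set $Z_N\subset\supp w$ on which $N\ell\in[0,\frac12]+\mathbb Z$, and $\vol\varphi_N(Z_N)<\epsilon$.
\end{enumerate}
Here, $W_\eta$ and $\mathcal A_{\tau'}$ are taken with respect to~$g$.
\end{lemma}

\begin{proof}
\emph{Step 1: The tolerance.} Let $\mathcal B$ be the ball of forms $\Gamma'$ with $|\Gamma'-\Gamma|\le\tau(\Gamma)^{1/2}|\Gamma|$. Let $\mathcal E$ be the convex hull of the forms $E'$ with $(\Gamma,E')\in\mathcal A_\tau$ and the forms $\mu Q(\Gamma')$ with $\Gamma'\in\mathcal B$ and $0<\mu<\tau(\Gamma)$. The elements of $\mathcal E$ have norm at most $C\tau(\Gamma)|\Gamma|$, where $C$ depends only on $n$ and a bound for~$\kappa(\Gamma)$. Since $Q$ and $\tau'$ are continuous, we can choose $\tau$ so small that, for all $\Gamma>0$,
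\begin{align}\label{eq_tol}
\mathcal B\times\mathcal E\subset\mathcal A_{\tau'},\qquad \Gamma-2\xi\odot P(E'-E'')\xi\in\mathcal B,\quad E',E''\in\mathcal E\cup\{0\}.
\end{align}
This choice does not involve~$a$.

\emph{Step 2: A path.} We work on a relatively compact neighbourhood of $\supp w$ in~$U$. All estimates are uniform there. Let $E_0$ be any tensor field with $(\Gamma,E_0)\in\mathcal A_\tau$. Choose smooth monotone functions $\omega,\rho,\alpha$ of $t\ge0$ such that
\begin{align*}
\omega(0)&=1, & \omega(t)&=0~\mbox{for}~t\ge1,\\
\rho(t)&=0~\mbox{for}~t\le1, & \rho(t)&=t~\mbox{for}~t\ge2,\\
\alpha(t)&=0~\mbox{for}~t\le t_*, & \alpha(t)&=a~\mbox{for}~t\ge t_*+1,
\end{align*}
where $t_*>2$ will be large. Write $[v]_\alpha=v-\frac{\alpha}{1+\alpha}\pi_Vv$. By~\eqref{eq_alg},
\begin{align}\label{eq_solve}
P(X+\alpha W_\eta(X))\xi=v\qquad\mbox{for}~X=-2\xi\odot[v]_\alpha.
\end{align}
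Given a small constant $\mu>0$, define
\begin{align*}
\Gamma^0(t)&=(1+\rho)B_\alpha-2\xi\odot[P(\Gamma+E_0)\xi]_\alpha,\\
E(t)&=\omega E_0+(1-\omega)\mu Q(\Gamma^0(t)),\\
\Gamma(t)&=\Gamma^0(t)+2\xi\odot[P(E(t))\xi]_\alpha,\\
\Psi(t)&=\Gamma(t)+\alpha W_\eta(\Gamma(t))+E(t).
\end{align*}
Then $\Gamma(0)=\Gamma$ and $E(0)=E_0$. Since $Y_\alpha$ is a $\xi$-layer, formula~\eqref{eq_solve} yields
\begin{align}\label{eq_slice}
P(\Psi(t))\xi=P(\Gamma+E_0)\xi,\qquad \Gamma(t)|_{\xi^\perp}=(1+\rho)\Gamma|_{\xi^\perp}.
\end{align}

We claim that the pairs $(\Gamma(t),E(t))/(1+\rho)$ stay in a compact subset of~$\mathcal A_{\tau'}$. For $t\le1$, we have $\Gamma(t)=\Gamma-2\xi\odot P(E_0-E(t))\xi$, and the claim follows from~\eqref{eq_tol}. For $t\le t_*$,
\begin{align*}
\Gamma^0(t)=\Gamma^0(0)+\rho W_\xi(\Gamma),\qquad \Gamma^0(0)\in\mathcal B.
\end{align*}
For $t\ge t_*$, the form $\Gamma^0(t)$ differs from $(1+\rho)B_\alpha\ge(1+\rho)W_\xi(\Gamma)$ by a bounded amount. Thus, we can fix $t_*$ so that $\Gamma^0(t)/(1+\rho)$ stays in a compact set of positive-definite forms, independent of~$E_0$. For $t\ge1$, we then have
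\begin{align*}
|\Gamma(t)-\Gamma^0(t)|=O(\mu)(1+\rho),\qquad |E(t)-\mu Q(\Gamma(t))|=O(\mu^2)(1+\rho).
\end{align*}
The claim follows for all $\mu$ below a threshold independent of~$E_0$.

As $t\to\infty$, the quotient $\Psi(t)/t$ converges uniformly to a smooth tensor field $Y^\mu=Y_a+O(\mu)$ that does not depend on~$E_0$. We now fix $\mu$ so small that
\begin{align*}
E_0=E+w(Y_a-Y^\mu)
\end{align*}
satisfies $(\Gamma,E_0)\in\mathcal A_\tau$, and we use this $E_0$. With these choices,
\begin{align}\label{eq_base}
R(g)=K+\Psi(0)+wY^\mu.
\end{align}

By~\eqref{eq_slice}, the form $\Gamma(t)/(f(1+\rho))$ agrees with $\varphi^*T$ on~$\xi^\perp$. Hence there is a unique vector $u(t)$, on the same side of $d\varphi(\xi^\perp)$ as $d\varphi(\xi)$, such that
\begin{align*}
A(t)=d\varphi+(u(t)-d\varphi(\xi))\otimes\xi\qquad\mbox{satisfies}\qquad f(1+\rho)A(t)^*T=\Gamma(t).
\end{align*}
It depends smoothly on all the variables, $A(0)=d\varphi$, and $A(t)$ stays in a compact set of invertible maps.

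\emph{Step 3: A loop.} Let $\phi\ge0$ be supported in $(0,1)$ and have integral~1. Given $\theta\in(0,\frac12)$, put
\begin{align*}
t(x,s)=w(x)\theta^{-1}\phi(s/\theta),\qquad s\in[0,1],
\end{align*}
and extend periodically in~$s$. Substitute this function for $t$ in the path, and denote means over $s$ by a bar. Since $t(x,s)$ has mean $w(x)$ and vanishes for $s\in[\theta,1]$,
\begin{align*}
\overline\Psi\to\Psi(0)+wY^\mu,\qquad \overline u\to d\varphi(\xi)
\end{align*}
uniformly as $\theta\to0$. By~\eqref{eq_slice}, $L=\Psi(t)-\overline\Psi$ is a $\xi$-layer. Both $L$ and $b=u(t)-\overline u$ vanish where $w$ does. In view of~\eqref{eq_base}, the differences
\begin{align*}
R(g)+L-(K+\Psi(t)),\qquad d\varphi+b\otimes\xi-A(t)
\end{align*}
tend to zero uniformly with~$\theta$. Apply Lemma~\ref{lem_osc}, and set $f_N=f(1+\rho(t))$ and $\alpha_N=\alpha(t)$ with $t=t(x,N\ell(x))$. If $\theta$ is small and then $N$ is large, the pair $(\Gamma_N,E_N)/(1+\rho)$ is as close as we wish to $(\Gamma(t),E(t))/(1+\rho)$. Statement~2 follows, because $\rho$ is bounded once $\theta$ is fixed. Statement~1 is clear.

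Finally, let $Z_N$ be the subset of $\supp w$ on which $N\ell\in[0,\theta]+\mathbb Z$. For large $N$, its volume is $O(\theta)$, and $d\varphi_N$ is bounded independently of~$\theta$. This gives statement~3.
\end{proof}

We will repeatedly use the following observation. If $Z$ is compact and $\vol\varphi(Z)<\epsilon$, then $\vol\varphi'(Z)<\epsilon$ for all $\varphi'$ sufficiently $C^0$-close to~$\varphi$.

\begin{proposition}\label{prop_remove}
For every tolerance $\tau''$, there is a tolerance $\tau$ with the following property. Suppose $w_j$ and $\Pi_j$ are as in Lemma~\ref{lem_decomp} and a triple $(g,\varphi,f)$ satisfies
\begin{align*}
R(g)=\sum_{j=1}^mw_j\Pi_j(g)+\Gamma+E,\qquad (\Gamma,E)\in\mathcal A_\tau.
\end{align*}
Given $\epsilon>0$, there is a triple $(g',\varphi',f')$ such that
\begin{align*}
R(g')=\sum_{j=1}^{m-1}w_j\Pi_j(g')+\Gamma'+E',\qquad (\Gamma',E')\in\mathcal A_{\tau''},
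\end{align*}
where $\Gamma'=f'\varphi'^*T$ and $\mathcal A_{\tau''}$ is taken with respect to~$g'$. In addition, $g'$ is $\epsilon$-close to $g$ in $C^1$, $\varphi'$ is $\epsilon$-close to $\varphi$ in $C^0$, $f'\ge f$, and $\vol\varphi'(\supp(f'-f))<\epsilon$.
\end{proposition}

\begin{proof}
Obtain $\tau'$ from $\tau''$, and then $\tau$ from $\tau'$, by Lemma~\ref{lem_key}. Write $K(g)=\sum_{j<m}w_j\Pi_j(g)$, $\ell=\ell_m$ and $\ell'=\ell_m'$. Let $\xi$ be the direction of~$\ell$. Choose the function $\lambda$ so that $d\ell'-\lambda d\ell$ is orthogonal to $\xi$, and normalise this covector to get~$\eta$. Then $\Pi_m(g)=\xi^2+\eta^2$. By~\eqref{eq_Y}, for large $a$ we may replace $w_m\Pi_m(g)$ with $w_mY_a/(2pa^2)$ and absorb the difference in $E$ without leaving~$\mathcal A_\tau$. Lemma~\ref{lem_key} gives triples with
\begin{align*}
R(g_N)=K(g)+\alpha_NW_\eta(\Gamma_N)+\Gamma_N+E_N.
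\end{align*}

The field $\eta$ need not be the direction of a phase. To deal with this, take a 1-periodic function $\phi$ whose derivative is~1 on $[0,\frac12]$, and put
\begin{align*}
\ell''=\ell'-N^{-1}\lambda\,\phi(N\ell).
\end{align*}
For large $N$, this is a phase near~$\supp w_m$. On $\supp\alpha_N$, we have $d\ell''=d\ell'-\lambda d\ell+O(N^{-1})$. Thus, the direction $\xi''$ of $\ell''$ with respect to $g_N$ equals $\eta+o(1)$ there. By statement~2 of Lemma~\ref{lem_key}, we can fix $N$ so large that
\begin{align*}
R(g_N)=K(g_N)+\alpha_NW_{\xi''}(\Gamma_N)+\Gamma_N+\tilde E,\qquad (\Gamma_N,\tilde E)\in\mathcal A_{\tau'},
\end{align*}
with everything now taken with respect to~$g_N$.

Apply Lemma~\ref{lem_key} again, with the phase $\ell''$, the constant $a=0$ and the function $w=\alpha_N$. This removes the second term on the right-hand side and creates no new one. Taking the new frequency large and using statement~2 once more, we may replace $g_N$ with the new metric $g'$ in $K$ and in~$\mathcal A_{\tau''}$. The remaining assertions follow from statements~1 and~3 and the observation above.
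\end{proof}

\subsection{From approximate to exact solutions}\label{sub_exact}

The forms $Q_\xi(\Gamma)$ describe the averaged quadratic effect of a small oscillation in the direction~$\xi$. Lemma~\ref{lem_span} allows us to steer this effect so as to cancel the error exactly.

\begin{proposition}\label{prop_exact}
For every $\epsilon\in(0,1)$, there is a tolerance $\tau$ with the following property. Suppose $g$ and $\Gamma$ are Riemannian metrics on $M$ such that $(\Gamma,R(g)-\Gamma)\in\mathcal A_\tau$. Then there are a metric $g'$, a diffeomorphism $\psi$ and a function $F$ such that
\begin{align}\label{eq_exact}
R(g')=F\psi^*\Gamma,\qquad |F-1|<\epsilon.
\end{align}
One can take $g'$ arbitrarily close to $g$ in $C^1$ and $\psi$ arbitrarily close to the identity in~$C^0$.
\end{proposition}

\begin{proof}
\emph{Step 1: Conventions.} Put $\gamma=|\Gamma|$ and $\hat\Gamma=\Gamma/\gamma$. At each point, the numbers $\mu$ satisfying~\eqref{eq_A} form an open interval. A partition of unity therefore gives a function $\delta>0$ and a tensor field $e$ with
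\begin{align}\label{eq_delta}
\gamma^{-1}R(g)=\hat\Gamma+\delta^2\big(Q(\hat\Gamma)+e\big),\qquad \delta^2<\tau(\Gamma),\qquad |e|<\tau(\Gamma).
\end{align}
In this proof, $C$ and the constants implied by $O$ depend only on $n$ and a bound for $\kappa(\Gamma)$ \emph{at the point under consideration}. We are free to choose the function~$\tau$. Hence we may assume, at every point, any finite number of inequalities of the form $C\delta^p\log\frac1\delta\le\delta^q$ with $p>q$. Constants denoted by $C_*$ may depend on $g$, $\Gamma$ and~$\delta$. The frequency $N$ is chosen last. Since $\delta$ has a positive minimum, a term that tends to zero uniformly as $N\to\infty$ can be absorbed in any fixed power of~$\delta$.

Write $D=N^{-1}\nabla$. For a tensor field $s$, define
\begin{align*}
|s|_x=\sup_{B(x,1/N)}|s|+N^{-1/2}[s]_{C^{0,1/2}(B(x,1/N))},\qquad |s|_{x,k}=\sum_{j=0}^k|D^js|_x,\qquad \|s\|_k=\sup_x|s|_{x,k}.
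\end{align*}
The notation $s=O(\delta^p)$ means $|s|_x\le C\delta(x)^p$ for all~$x$. For a symmetric tensor field $h$ and a vector field $Z$, set
\begin{align*}
\beta h&=N^{-1}\big(\operatorname{div}h-\tfrac12d\tr h\big),\qquad \mathcal Lh=\varsigma\big(-\tfrac12\tr D^2h+\sym D\beta h\big),\\
(\mathcal HZ)(X,Y)&=\hat\Gamma(D_XZ,Y)+\hat\Gamma(X,D_YZ).
\end{align*}
We will take
\begin{align}\label{eq_ansatz}
g'=g+N^{-2}\gamma h,\qquad \psi=\exp(N^{-1}Z),\qquad \|h\|_2+\|Z\|_1\le C_*.
\end{align}
By~\eqref{eq_linRic}, up to errors that tend to zero in the norm $\|\cdot\|_0$,
\begin{align}\label{eq_expand}
\gamma^{-1}R(g')=\gamma^{-1}R(g)+\mathcal Lh,\qquad \gamma^{-1}\psi^*\Gamma=(I+DZ)^*\hat\Gamma.
\end{align}

\emph{Step 2: An approximate inverse.} Consider the operator
\begin{align*}
\mathcal P(h,Z)=(\mathcal Lh-\mathcal HZ,\beta h).
\end{align*}
When the coefficients are constant, $\beta\mathcal L=0$ and $\beta\mathcal HZ=\hat\Gamma\tr D^2Z$. The equation $\mathcal P(h,Z)=(s,\sigma)$ is then solved, at nonzero frequencies, by the formulas
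\begin{align}\label{eq_inverse}
\hat\Gamma\tr D^2Z=-\beta s,\qquad -\tfrac12\tr D^2h=\varsigma(s+\mathcal HZ)-\sym D\sigma.
\end{align}
In particular, $DZ$ is obtained from $s$ alone by a Fourier multiplier homogeneous of degree~0.

Cover $M$ by open sets $O_k$ of diameter less than $r$, at most $n+1$ of them meeting at any point. Use normal coordinates centred at $x_k\in O_k$ on~$O_k$. Let $r$ be so small that $\delta$ and $\kappa(\Gamma)$ vary by less than a factor of~2 on each~$O_k$. Take a subordinate partition of unity $(\rho_k)$ and cutoffs $\tilde\rho_k$, supported in $O_k$ and equal to~1 on~$\supp\rho_k$. Let $\mathcal P_k$ be the operator $\mathcal P$ with coefficients frozen at~$x_k$. Let $J_k$ be the Fourier multiplier with symbol $\chi(\zeta/(N\delta(x_k)^2))$, where $\chi$ is a fixed even cutoff equal to~1 near the origin. For $q=(s,\sigma)$, define
\begin{align*}
\mathcal Sq=\sum_k\tilde\rho_k\mathcal P_k^{-1}(1-J_k)(\rho_kq),\qquad \mathcal Kq=\sum_k\tilde\rho_kJ_k(\rho_kq).
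\end{align*}
The operator $\mathcal K$ acts componentwise and has smooth values. Put $\|q\|=\|s\|_0+\|\sigma\|_1$. The standard H\"older estimates for Fourier multipliers, applied in the coordinates $Nx$, show that $(h,Z)=\mathcal Sq$ satisfies $\|h\|_2+\|Z\|_1\le C_*\|q\|$. Here, $C_*$ is independent of $r$ once $N$ is large. Moreover,
\begin{align}\label{eq_param}
\mathcal P\mathcal Sq=q-\mathcal Kq+\mathcal Rq,\qquad \|\mathcal Rq\|\le(C_*r+o(1))\|q\|.
\end{align}
Indeed, $\mathcal R$ consists of the errors from freezing the coefficients and of terms containing a factor~$N^{-1}$. Fix $r$ so that $\|\mathcal Rq\|\le(\min\delta)^3\|q\|$ for large~$N$.

We also need local bounds. If $s=O(\delta^p)$ and $(h,Z)=\mathcal S(s,\sigma)$, then
\begin{align}\label{eq_local}
DZ=O\big(\delta^p\log\tfrac1\delta\big),\qquad \mathcal Ks=O(\delta^p),\qquad |D\mathcal Ks|_{x,1}+|\mathcal KDs|_x\le C\delta^{p+2}.
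\end{align}
To see the first, split the multiplier into its part at frequencies $|\zeta|\ge N$, which is bounded on the rescaled H\"older space, and $O(\log\frac1\delta)$ dyadic pieces, whose kernels are bounded in~$L^1$. The others hold because the kernel of $D^jJ_k$ has $L^1$-norm at most~$C\delta(x_k)^{2j}$.

\emph{Step 3: The oscillations.} Lemma~\ref{lem_span} has the following consequence. Suppose the unit vectors $\xi_i$ are within $C^{-1}$ of an isometric copy of $\Xi$, and $|y'|\le C^{-1}$. Then
\begin{align}\label{eq_steer}
Q(\hat\Gamma)+y'=\lambda\hat\Gamma+\sum_ic_iQ_{\xi_i}(\hat\Gamma),\qquad |\lambda|\le C,\qquad C^{-1}\le c_i\le C.
\end{align}
The coefficients can be chosen smooth in all the data and affine in~$y'$. It suffices to start from the weights $\omega_\xi$ and correct them by the least-norm solution of a surjective linear system.

Choose a second cover of $M$, by small sets $U_l$ that lie in normal coordinate charts and form $n+1$ families of pairwise disjoint sets. Take functions $\chi_l$ supported in $U_l$ with $\sum\chi_l^2=1$. On $U_l$, consider the phases $\ell_{li}(x)=m_{li}\langle v_i,x\rangle$, where $v_i$ runs through~$\Xi$. We let the integer $m_{li}\in[1,(n+1)|\Xi|]$ depend injectively on the pair formed by $i$ and the family containing~$U_l$. If the sets are small enough, then~\eqref{eq_steer} applies to the directions $\xi_{li}$, and $|d\ell_{li}|$ is within $\frac14$ of~$m_{li}$. Therefore, the sum and the difference of any two distinct phases have differentials of norm at least~$\frac12$ on their common domain.

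Let $\mathcal X$ be the set of pairs $q=(s,\sigma)$ such that
\begin{align*}
|s|_x\le\delta(x)^{7/4},\qquad |\mathcal Ks|_x\le\delta(x)^{9/4},\qquad \|\sigma\|_1\le1
\end{align*}
for all~$x$. Given $q\in\mathcal X$, put $y=\delta^{-2}\mathcal Ks$. By~\eqref{eq_local}, $y=O(\delta^{1/4})$ and $|Dy|_{x,1}\le C\delta^{7/4}$. Apply~\eqref{eq_steer} on $U_l$ with $y'=e-y$, call the coefficients $\lambda_l$ and $c_{li}$, and define
\begin{align*}
a_{li}=\delta\chi_l\sqrt{2c_{li}},\qquad \nu=\delta^2\sum_l\chi_l^2\lambda_l.
\end{align*}
From now on, we write a single index $j$ for the pair $(l,i)$. The functions $a_j$ and $\nu$ are smooth, and
\begin{align}\label{eq_feedback}
\delta^2\big(Q(\hat\Gamma)+e\big)-\nu\hat\Gamma-\frac12\sum_ja_j^2Q_{\xi_j}(\hat\Gamma)=\mathcal Ks.
\end{align}
They satisfy $a_j=O(\delta)$, $\nu=O(\delta^2)$ and $|Da_j|_{x,1}\le C\delta^{11/4}$.

Let $H_j$ be the restriction of $\hat\Gamma$ to $\xi_j^\perp$, extended by zero. Put $b_j=\hat\Gamma^{-1}P(\hat\Gamma)\xi_j$ and $t_j=a_j\cos(N\ell_j)$. Define
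\begin{align*}
F=1+\nu+\sum_jt_j,\qquad h_1=2\varsigma\sum_j\frac{t_j}{|d\ell_j|^2}H_j,\qquad Z_1=\sum_j\frac{a_j\sin(N\ell_j)}{|d\ell_j|}b_j.
\end{align*}
Set $(h_2,Z_2)=\mathcal Sq$, and use $h=h_1+h_2$ and $Z=Z_1+Z_2$ in~\eqref{eq_ansatz}. We have
\begin{align*}
\mathcal Lh_1&=\sum_jt_jW_{\xi_j}(\hat\Gamma)+O(\delta^{11/4}),\\
DZ_1&=\sum_jt_jb_j\otimes\xi_j+O(\delta^{11/4}),\qquad DZ_2=O(\delta^{5/3}).
\end{align*}
Expanding the product, we find
\begin{align*}
F(I+DZ)^*\hat\Gamma=(1+\nu)\hat\Gamma+\sum_jt_jW_{\xi_j}(\hat\Gamma)+\sum_{i,j}t_it_jQ_{ij}+\mathcal HZ_2+O(\delta^{8/3}),
\end{align*}
where $Q_{ij}=2\xi_j\odot P(\hat\Gamma)\xi_j+\hat\Gamma(b_i,b_j)\,\xi_i\odot\xi_j$. Note that $Q_{jj}=Q_{\xi_j}(\hat\Gamma)$. The terms linear in $t_j$ cancel against~$\mathcal Lh_1$. Combining~\eqref{eq_delta}, \eqref{eq_expand}, \eqref{eq_param} and~\eqref{eq_feedback}, we obtain
\begin{align}\label{eq_residual}
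\gamma^{-1}\big(R(g')-F\psi^*\Gamma\big)=s-\Omega(q)-\Theta(q),
\end{align}
where
\begin{align*}
\Omega(q)=\sum_{i,j}t_it_jQ_{ij}-\frac12\sum_ja_j^2Q_{jj}=O(\delta^2),\qquad \Theta(q)=O(\delta^{8/3}).
\end{align*}
We regard~\eqref{eq_residual} as the definition of~$\Theta(q)$.

\emph{Step 4: The fixed point.} At each point, $\Omega(q)$ is a sum of at most $C$ terms of the form $G\cos(N\ell)$ with $|d\ell|\ge\frac12$, $G=O(\delta^2)$ and $DG=O(\delta^{15/4})$. Such a term equals a contraction of
\begin{align*}
D\big(|d\ell|^{-2}\sin(N\ell)\,\nabla\ell\otimes G\big)
\end{align*}
up to an error $O(\delta^{15/4})$. By~\eqref{eq_local}, $\mathcal K\Omega(q)=O(\delta^{15/4})$ and $\mathcal K\Theta(q)=O(\delta^{8/3})$. Consequently, the map
\begin{align*}
q\mapsto\big(\Omega(q)+\Theta(q),\,-(\mathcal Rq)_2\big)
\end{align*}
sends $\mathcal X$ into itself; the subscript denotes the second component. For fixed $N$, the set $\mathcal X$ is nonempty, convex and compact in $C^{0,1/4}\times C^{1,1/4}$, and the map is continuous in this topology. Schauder's theorem gives a fixed point. By~\eqref{eq_residual} and~\eqref{eq_param}, it satisfies
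\begin{align}\label{eq_system}
R(g')=F\psi^*\Gamma,\qquad \beta\big(N^2\gamma^{-1}(g'-g)\big)=\beta h_1-\mathcal K\sigma.
\end{align}
Since $F-1$ and $DZ$ are $O(\delta)$, we may assume $|F-1|<\epsilon$ and $|DZ|<\frac12$. As in Lemma~\ref{lem_osc}, $\psi$ is then a diffeomorphism for large~$N$. The closeness assertions follow from~\eqref{eq_ansatz}.

\emph{Step 5: Regularity.} So far, $g'\in C^{2,1/2}$ and $\psi\in C^{1,1/2}$. However, $F$ and the right-hand side of the second equation in~\eqref{eq_system} are smooth. We claim that~\eqref{eq_system} is elliptic for $(g',\psi)$ in the sense of Douglis and Nirenberg. The unknowns have weights~2 and~1, and the equations have weights~0 and~$-1$.

The system is square. Suppose $(\dot g,\dot\psi)$ is in the kernel of its principal symbol at a covector $\zeta\ne0$. Apply the symbol of the Bianchi operator of $g'$ to the first equation. As in~\eqref{eq_inverse}, this gives $\dot\psi=0$. Then $\dot g$ is in the kernel of the symbol of~\eqref{eq_linRic} for $g'$, so $\dot g=\zeta\odot X$ for some covector~$X$. The second equation now reads $|\zeta|^2X=0$, which proves the claim. The interior regularity theorem for nonlinear elliptic systems (see~\cite{ADN} and~\cite[Section~6.8]{Mo}) states that, when the equations are smooth, a solution whose components of weight $k$ lie in $C^{k,\alpha}$ is smooth. Thus, $g'$ and $\psi$ are smooth.
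\end{proof}

\subsection{The completion of the proof of Theorem~\ref{thm_main}}\label{sub_final}

Take $c_0$ from Lemma~\ref{lem_initial}. Given $c\in(0,c_0)$, that lemma provides a diffeomorphism $\varphi_0$, as close to the identity as we wish, such that $K_0=R(g_0)-\Gamma_0$ takes values in $\mathcal C$ for $\Gamma_0=c\varphi_0^*T$. Apply Lemma~\ref{lem_decomp} to $K_0$, and let $m$ be the number of terms. Let $\tau_0$ be the tolerance given by Proposition~\ref{prop_exact} for our~$\epsilon$. For $j=1,\ldots,m$, obtain $\tau_j$ from $\tau_{j-1}$ by Proposition~\ref{prop_remove}. If the constant $\mu>0$ is small enough, then
\begin{align*}
R(g_0)=\sum_{j=1}^mw_j\Pi_j(g_0)+\Gamma_0+\mu Q(\Gamma_0),\qquad (\Gamma_0,\mu Q(\Gamma_0))\in\mathcal A_{\tau_m}.
\end{align*}

Starting from $(g_0,\varphi_0,c)$, apply Proposition~\ref{prop_remove} $m$ times, each time making the changes small enough to preserve the earlier volume bounds. We arrive at a triple $(g_1,\varphi_1,f_1)$ with
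\begin{align*}
(\Gamma_1,R(g_1)-\Gamma_1)\in\mathcal A_{\tau_0},\qquad \Gamma_1=f_1\varphi_1^*T.
\end{align*}
Here, $g_1$ is close to $g_0$ in $C^1$, and $\varphi_1$ is close to the identity in~$C^0$. The function $f_1\circ\varphi_1^{-1}$ is at least $c$ everywhere and equals $c$ outside a set of volume less than~$\epsilon$.

Proposition~\ref{prop_exact} yields $g'$, $\psi$ and $F$ with $R(g')=F\psi^*\Gamma_1$ and $|F-1|<\epsilon$. Set
\begin{align*}
\Phi=\varphi_1\circ\psi,\qquad g=(\Phi^{-1})^*g',\qquad f=(F\circ\Phi^{-1})(f_1\circ\varphi_1^{-1}).
\end{align*}
Then $R(g)=fT$, and all the assertions of the theorem hold.\qed

\subsection{Two corollaries}

\begin{corollary}\label{cor_pos}
The following statements are equivalent for a closed connected manifold $M$ of dimension at least~3:
\begin{enumerate}
\item $M$ carries a metric of positive Ricci curvature.
\item For every positive-definite symmetric (0,2)-tensor field $T$ on $M$, there are a metric $g$ and a function $f>0$ such that $\Ric g=fT$.
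\end{enumerate}
\end{corollary}

\begin{proof}
The second statement obviously implies the first. The converse is Theorem~\ref{thm_main} with $\varsigma=1$.
\end{proof}

\begin{corollary}\label{cor_neg}
Let $M$ be a closed connected manifold of dimension at least~3. For every negative-definite symmetric (0,2)-tensor field $T$ on $M$, there are a metric $g$ and a function $f>0$ such that $\Ric g=fT$.
\end{corollary}

\begin{proof}
According to~\cite{L94}, every such manifold carries a metric of negative Ricci curvature. Apply Theorem~\ref{thm_main} to $-T$ with $\varsigma=-1$.
\end{proof}

\section{Homogeneous spaces}\label{sec_hom}

Let $G$ be a compact connected Lie group, and let $M=G/H$ be a homogeneous space of dimension at least~3. If $\pi_1(M)$ is finite, then a normal homogeneous metric on $M$ has positive Ricci curvature; see~\cite{Be}. If it is infinite, Myers's theorem rules out positive Ricci curvature. Corollary~\ref{cor_pos} thus takes the following form.

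\begin{proposition}
Let $T$ be a positive-definite symmetric (0,2)-tensor field on $G/H$, not necessarily invariant. Equation~\eqref{eq_conf} has a solution with $f>0$ if and only if $\pi_1(G/H)$ is finite.
\end{proposition}

When both $T$ and $g$ are $G$-invariant, the function $f$ in~\eqref{eq_conf} must be constant. In the invariant category, equations~\eqref{eq_const} and~\eqref{eq_conf} therefore coincide. The inequalities of~\cite{P16,GP} are sharp in that category for spaces with two inequivalent isotropy summands. The proposition shows that, for~\eqref{eq_conf}, they restrict only the symmetry of a solution.

\begin{example}
Let $M=\mathbb CP^3=Sp(2)/Sp(1)U(1)$. An invariant $T>0$ is determined by two numbers $z_1,z_2>0$, which scale the fibres and the base of the twistor fibration over~$S^4$. By~\cite[Proposition~3.1]{P16} and~\cite[Section~3]{GP}, an invariant solution exists if and only if $z_1/z_2$ exceeds a certain positive threshold. Theorem~\ref{thm_main} solves~\eqref{eq_conf} for all $z_1$ and~$z_2$. Below the threshold, none of the solutions is invariant.
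\end{example}

\section{Ricci iterations}\label{sec_iter}

A Ricci iteration, in the sense of Y.~Rubinstein~\cite{Ru}, is a sequence of metrics with $\Ric g_i=g_{i-1}$. On homogeneous spaces, such sequences were constructed in~\cite{PR,GP} under strong assumptions on the isotropy. If every step is allowed a conformal factor, no assumption is needed beyond the obvious one.

\begin{proposition}
Let $M$ be a closed connected manifold of dimension at least~3 that admits positive Ricci curvature. Given any metric $g_1$ on $M$, there exist metrics $g_i$ and functions $f_i>0$ such that $\Ric g_i=f_ig_{i-1}$ for all $i\ge2$.
\end{proposition}

\begin{proof}
Apply Corollary~\ref{cor_pos} successively with $T=g_1,g_2,\ldots$.
\end{proof}

\end{document}
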